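\documentclass[12pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathfrak{A}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\begin{center}
\textbf{\Large On the classification of quadratically integrable Hamiltonian systems in arbitrary dimension}\\[3mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the local structure of analytic natural Hamiltonian systems with $n$ degrees of freedom and $n$ commuting integrals quadratic in the momenta, for every $n$ and every metric, without assuming that the Killing tensors commute. We require only that the scalar parts of the integrals are independent and that their leading parts have no common complex zero. Every such system is composed, by a block version of St\"ackel's construction, of one--dimensional blocks, three--dimensional blocks and members of two explicit series, of Airy and of Lauricella type. The latter series contains nonseparable Riemannian systems in every dimension. On spaces of constant curvature both series can be dispensed with. There the failure of separability discovered by \v{S}nobl is a purely three--dimensional phenomenon.
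\medskip

\noindent {\it Keywords\/}: integrability; separability; natural Hamiltonians; Killing tensors; cubic forms
\end{abstract}

\section{Introduction}

The search for integrable potentials initiated by Makarov, Smorodinsky, Valiev and Winternitz~\cite{MSVW} established the view that a natural Hamiltonian in the three--dimensional Euclidean space with two commuting quadratic integrals must separate. \v{S}nobl~\cite{Snobl} noticed that their derivation leaves out one case and, starting from the list of leading order terms in~\cite{MS}, found a nonseparable potential which belongs to it. In that case the Killing tensors of the integrals do not commute as linear operators.

The general theory excludes this possibility by assumption. Eisenhart~\cite{Eis} and Kalnins and Miller~\cite{KM} showed that simultaneously diagonalizable Killing tensors in involution come from St\"ackel's construction. Bolsinov, Konyaev and Matveev~\cite{BKM} recently extended this to commuting Killing tensors with Jordan blocks. Beyond that setting there are examples, such as the one in~\cite{Snobl} or those in~\cite{PT}, where some of the integrals are of higher order. One would like to know what replaces St\"ackel's theorem when the assumption is dropped, and whether new nonseparable systems keep appearing as the dimension grows.

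We answer both questions under a nondegeneracy condition which holds for generic St\"ackel systems and for the system of~\cite{Snobl}. We find all indecomposable systems with $n\geq4$ and show how a general system is assembled from indecomposable ones. This reduces the classification in every dimension to the three--dimensional problem posed in~\cite{Snobl}, which we do not treat here.

\section{Review of the determining equations and the main results}\label{sec:review}

Let us consider $n$ Poisson commuting functions
\begin{equation}\label{Ham}
H_a=\tfrac12K_a(p,p)+m_a(x),\qquad a=1,\dots,n,
\end{equation}
on the cotangent bundle of a connected $n$--dimensional manifold $M$. In mechanics $K_1$ is the inverse metric and $m_1=V$ is the potential. All data are analytic and our statements are local. Except in Sections~\ref{sec:curv} and~\ref{sec:example} we work over $\C$. For $\lambda\in\C^n$ we write $K_\lambda=\sum\lambda_aK_a$, and similarly for $m_\lambda$ and $H_\lambda$.

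The terms of first and third order in the momenta in $\{H_a,H_b\}=0$ read
\begin{equation}\label{det}
K_a\,dm_b=K_b\,dm_a,\qquad \{K_a,K_b\}=0 .
\end{equation}
After lowering an index, the first equation gives $dm_a=K_a\,dV$ and $[K_a,K_b]\,dV=0$. The commutator is the matrix which was assumed to vanish in~\cite{MSVW}.

We call the system \emph{nondegenerate} if
\begin{itemize}
\item[(N1)] the functions $m_1,\dots,m_n$ are functionally independent,
\item[(N2)] at some point the quadratic forms $K_1,\dots,K_n$ have no common nonzero complex zero.
\end{itemize}
Both conditions then hold at a generic point. We call the system \emph{indecomposable} if a generic cotangent space is not a direct sum of two nonzero subspaces which are orthogonal with respect to all $K_a$.

Every St\"ackel system satisfies (N2), and it satisfies (N1) for a generic potential. The system of~\cite{Snobl} is nondegenerate as well. In the notation used there, its three leading parts at the origin are diagonal, with determinant proportional to $ab^4(1-a)(1-a+a^2)\neq0$, and its scalar parts are independent because the quartic $u$ contains the monomial $xyz$.

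Let us now describe the systems which will turn out to exhaust the list. We split the coordinates into groups. On each group of $k$ coordinates and their momenta we impose $k$ relations, affine in constants $h=(h_1,\dots,h_n)$. Such a set of relations will be called a \emph{block}. The symbols $\ell,\ell_0,\ell_\alpha$ stand for affine functions of $h$ with constant coefficients.
\begin{itemize}
\item[(S)] \emph{Separated variable}, $k=1$, with arbitrary functions $S_0,\dots,S_n$:
\[ \tfrac12p^2=S_0(q)+\textstyle\sum_aS_a(q)h_a . \]
\item[(T)] \emph{Three--dimensional block.} Here $\frac12K'_\alpha+m'_\alpha$, $\alpha=1,2,3$, is an indecomposable nondegenerate system with three degrees of freedom, and
\[ \tfrac12K'_\alpha(p,p)+\ell_0(h)\,m'_\alpha=\ell_\alpha(h). \]
\item[(A)] \emph{Airy block}, $k\geq4$. Here $c$ is a constant symmetric trilinear form on a $k$--dimensional space $U$, with $p\in U$ and $q,\ell(h)\in U^*$:
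\[ \tfrac12c(p,p,\cdot)+\ell_0(h)\,q=\ell(h). \]
\item[(L)] \emph{Lauricella block}, $k\geq4$. Let $\A=\C[\varepsilon]/(\varepsilon^d)\oplus\C^{k+1-d}$ with $d=1,2$ or $3$. Let $\tau:\A\to\C$ be the coefficient of $\varepsilon^{d-1}$ plus the sum of the last $k+1-d$ components. The position $q\in\A/\C1$ and the momentum $p\in\ker\tau$ are paired by $\tau(pq)$. The relations are obtained by eliminating the scalar $\mu$ from
\[ \tfrac12p^2+\mu\,e^{q}=\ell(h),\qquad \ell(h)\in\A . \]
\end{itemize}
If the $n$ relations can be solved for $h$, we call the solution $h_a=H_a(x,p)$ the \emph{composition} of the blocks. With blocks (S) only, this is St\"ackel's construction. Partial separation into blocks also goes back to St\"ackel, cf.~\cite{CR}, and the factor $\ell_0(h)$ is the coupling constant metamorphosis of~\cite{HGDR}.

\begin{theorem}\label{T1}
Near a generic point every nondegenerate system~\eqref{Ham} is a composition of blocks (S), (T), (A) and (L). The blocks correspond to the summands of the finest splitting of $T^*M$ which is orthogonal for all $K_a$. Conversely, every composition consists of commuting functions of the form~\eqref{Ham}.
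\end{theorem}

\begin{theorem}\label{T2}
Let a nondegenerate system be real, with $K_1$ the inverse of a Riemannian metric of constant curvature $\kappa$. If $\kappa>0$, all blocks have dimension one or three. If $\kappa\leq0$, every block of dimension $k\geq4$ is an Airy block. Denoting its coordinates by $q$ and the remaining ones by $z$, we then have
\begin{equation}\label{warp}
H_1=\rho(z)\Big(\tfrac12\textstyle\sum_{i=1}^kp_i^2+f\,q_1\Big)+H'(z,p_z),\qquad f=\mathrm{const},
\end{equation}
where $\rho$ is constant if $\kappa=0$. In all cases $H_1$ belongs to a composition of blocks (S) and (T) alone. In particular, it separates in orthogonal coordinates if no block is three--dimensional.
\end{theorem}

\begin{theorem}\label{T3}
For $n\geq3$ and real $w_0\neq0$ the functions
\begin{equation}\label{Laur}
H_i=\tfrac12p_i^2+e^{q_i}\Big(w_0+\tfrac12(p_1+\dots+p_n)^2\Big),\qquad i=1,\dots,n,
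\end{equation}
form an indecomposable nondegenerate system on $\R^n$. The Riemannian natural Hamiltonian $H=\sum H_i$ has no integrals of order at most two other than linear combinations of $1,H_1,\dots,H_n$. Its Hamilton--Jacobi equation does not separate in any coordinate system.
\end{theorem}

\section{The cubic form of a nondegenerate system}

At a generic point the differentials $dm_a$ form a basis of $U=T^*_xM$, so we may define
\begin{equation}\label{cubic}
c(dm_\lambda,u,v)=K_\lambda(u,v),\qquad u,v\in U .
\end{equation}
The first equation in~\eqref{det} says precisely that $c$ is totally symmetric. Let us put
\[
G(u)=c(u,\cdot,\cdot):U\to U^*,\qquad Q(u)=c(u,u,\cdot)\in U^*,\qquad \Delta(u)=\det G(u).
\]
Condition (N2) says that $c$ is \emph{smooth}, i.e.\ $Q(u)\neq0$ for $u\neq0$. A form is called a \emph{cone} if $G(u)=0$ for some $u\neq0$. It is called \emph{decomposable} if $U=U_1\oplus U_2$ nontrivially with $c(U_1,U_2,\cdot)=0$.

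Following Harrison~\cite{Har}, let $Z(c)$ be the space of all operators $T$ such that $c(Tu,v,w)=c(u,Tv,w)$.

\begin{lemma}\label{L1}
If $c$ is not a cone, $Z(c)$ is a commutative algebra. If $c$ is smooth, then $Z(c)\cong\C^r$, and its minimal idempotents give the unique splitting of $c$ into indecomposable forms, all of them smooth.
\end{lemma}

\begin{proof}
For $T,T'\in Z(c)$ we have
\[
c(TT'u,v,w)=c(u,Tv,T'w)=c(T'Tu,v,w).
\]
Hence $TT'=T'T$, and this product lies in $Z(c)$. Since $Q(Tu)=c(T^2u,u,\cdot)$, smoothness excludes nilpotent elements. Idempotents of $Z(c)$ are the same thing as splittings of $c$.
\end{proof}

The next statement was proved for $n\leq6$ and anticipated in general by Bricalli, Favale and Pirola~\cite{BFP}. We need it for all $n$ and therefore include a proof. Its first paragraph consists of observations found in~\cite{BFP}.

\begin{lemma}\label{L2}
Let $c$ be smooth and indecomposable, with $n=\dim U\geq2$. Then $n\geq3$, the polynomial $\Delta$ has no repeated factor, and the hypersurface $\Delta=0$ is normal. Its smooth points are those where $G$ has corank one.
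\end{lemma}

\begin{proof}
The map $Q:U\to U^*$ is finite of degree $2^n$, with differential $2G$. The variety
\[
\mathcal Z=\{(u,v):G(u)v=0\}=\{(u,v):Q(u+v)=Q(u-v)\}
\]
is finite over $U^*$ and is cut out by $n$ equations, so it has pure dimension $n$. Thus $G$ has corank one at a generic point of every component of $\Delta=0$. At a point of corank one with kernel $\C v$, the differential $d\Delta$ is a nonzero multiple of $Q(v)$. At a point of higher corank it vanishes. Hence $\Delta$ is reduced and its smooth points are as stated. It remains to show that $n\geq3$ and that $\mathcal Z$ has only one component besides $u=0$ and $v=0$. Indeed, the locus of corank at least two then has dimension at most $n-3$, and a hypersurface which is smooth in codimension one is normal.

\emph{Local monodromy.} Let $\mathcal B=Q(\{\Delta=0\})$ and let $y_0$ be a generic point of one of its components. Since $Q$ is finite, its restriction to $\Delta=0$ is generically an immersion. Therefore all ramified preimages of $y_0$ are folds, i.e.\ their kernel vectors satisfy $c(v,v,v)\neq0$. Let $\beta$ be a local equation of $\mathcal B$. As $G$ is symmetric, at a point $w$ of $\Delta=0$ near any of these folds the kernel of $G(w)$ is spanned by $d\beta(Q(w))\in U$.

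A small loop around $\mathcal B$ interchanges the two solutions $w\pm v$ of $Q(u)=y$ near each fold and fixes all other solutions. We have $G(w)v=0$ and $v\neq0$. Thus $b=Q(w)\in\mathcal B$, $v=t\,d\beta(b)$ for some $t\in\C$, and
\[
y=Q(w)+Q(v)=b+t^2\,Q(d\beta(b)).
\]
Because $c(d\beta,d\beta,d\beta)\neq0$, this equation determines $(b,t^2)$ near $(y_0,0)$ uniquely in terms of $y$. Consequently $\pm v$ is \emph{the same for all the folds over $y_0$}.

\emph{A root system.} Let $\mathcal U=-\mathcal U$ be the set of the $2^n$ branches $u(y)$ of $Q^{-1}$ at a base point. Let $E$ be their real span in the space of $U$--valued germs. The monodromy group $W$ is finite, acts linearly on $E$ and is transitive on $\mathcal U$. It is generated by the conjugates $s$ of the above loops. For each $s$ we have found $\alpha_s\in E$, the continuation of $2v$, such that
\[
su-u\in\{0,\pm\alpha_s\}\qquad\text{for all }u\in\mathcal U .
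\]
So $s$ is a reflection, and $\langle u,\alpha_s^\vee\rangle\in\{0,\pm1\}$ for the corresponding coroot. Each $\alpha_s$ is a difference of two branches, hence $\langle\alpha_{s'},\alpha_s^\vee\rangle$ is an integer. The sum of all branches is zero, so $W$ has no fixed vector and the $\alpha_s$ span $E$. Thus $R=\{\pm\alpha_s\}$ is a reduced root system with Weyl group $W$, and $\mathcal U$ is the orbit of a minuscule weight.

Suppose that $R=R_1\sqcup R_2$ is reducible. Write a branch accordingly as $u=u_1+u_2$ with $u_1,u_2\neq0$. The stabilizer of $u$ fixes $u_1$, so $u_1$ is a single--valued function of $u$ outside $Q^{-1}(\mathcal B)$. It is $O(|y|^{1/2})=O(|u|)$, hence $u_1=Tu$ with $T$ linear. Every branch has the symmetric Jacobian matrix $\frac12G(u)^{-1}$. Therefore the Jacobian matrix $\frac12TG(u)^{-1}$ of $u_1$ is symmetric too. This means that $T\in Z(c)$, so $T$ is a scalar. A reflection from $R_2$ which moves $u$ fixes $u_1=Tu$. Thus $u_1=0$, a contradiction.

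\emph{The list of minuscule weights.} For irreducible $R$ the minuscule orbits are the following~\cite[Ch.~VIII, \S7.3]{Bou}: the exterior powers for $A_l$, the spin weights for $B_l$, the vector weights for $C_l$ and $D_l$, the half--spin weights for $D_l$, and orbits of $27$ and $56$ elements for $E_6$ and $E_7$. Our orbit has $2^n\geq4$ elements and $\mathcal U=-\mathcal U$. This rules out $E_6$ and $E_7$. It also rules out $A_l$, since $\binom{2j}{j}$ has an odd prime factor for $j\geq2$. In type $C_l$, including $B_2$, some $s$ maps a branch to its negative. This would give $w=0$, whereas folds are nonzero.

For the spin weights of $B_l$ we have $l=n$, and for the half--spin weights of $D_l$, $l\geq5$, we have $l=n+1$. In both cases the branches are sums $\sum\pm e_i$ with nonzero $e_i\in E$. They all have the same value of $Q$, and the products of two signs are distinct nontrivial characters of the group of admissible signs. Hence $c(e_i,e_j,\cdot)=0$ for $i\neq j$. By smoothness the vectors $e_i(y)$ are then linearly independent for generic $y$. So $l=n$ and $c$ is a sum of cubes, contrary to indecomposability.

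Up to triality, only the vector orbit $\{\pm e_i\}$ of $D_l$, $l\geq4$, remains. Thus $n\geq3$, and $W$ has exactly three orbits on $\mathcal U\times\mathcal U$. These orbits correspond to the components of $\mathcal Z$.
\end{proof}

\section{Splitting into blocks}\label{sec:split}

Let $x_0$ be a generic point, and subtract constants so that $m_a(x_0)=0$. Near $x_0$, Lemma~\ref{L1} gives analytic subbundles with $T^*M=U_1\oplus\dots\oplus U_r$. By Lemma~\ref{L2} none of them has rank two. We write $p=\sum p_{(j)}$ accordingly.

Let us solve $H_a(x,p)=h_a$ near a point over $x_0$ where $\Delta(p)\neq0$. For each $h$ the solution $p(x,h)$ is a closed one--form. Changing the sign of $p_{(j)}$ preserves all $H_a$ and yields another solution, which is closed as well. Hence \emph{each $p_{(j)}(x,h)$ is closed}. As $h$ varies, these forms span $U_j$. There are thus groups of coordinates $x_{(j)}$ whose differentials span $U_j$. Since $p_{(j)}$ is closed, its components depend only on $x_{(j)}$ and $h$.

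If $dm_\lambda\in U_j$, then $K_\lambda$ involves only $p_{(j)}$, so that
\[
\tfrac12K_\lambda(p_{(j)},p_{(j)})=\textstyle\sum_a\lambda_a(h_a-m_a).
\]
In these equations we may freeze all coordinates other than $x_{(j)}$ at their values at $x_0$, because $p_{(j)}$ does not depend on them. We obtain $k=\operatorname{rank}U_j$ relations between $x_{(j)}$, $p_{(j)}$ and $h$. The relations for all $j$ together can be solved for $h$, as is evident at $x_0$. For $k=1$ we have a block (S).

Let $k\geq3$. After a linear change of the $H_a$ we may assume that $dm_1,\dots,dm_k$ span $U_j$ at $x_0$. The relations then take the form
\begin{equation}\label{rel}
\tfrac12K'_\alpha(p_{(j)},p_{(j)})+m'_\alpha+\textstyle\sum_{b>k}m^b_\alpha h_b=h_\alpha,\qquad\alpha=1,\dots,k.
\end{equation}
The coefficients depend on $x_{(j)}$ only. At $x_0$ we have $m'_\alpha=m_\alpha^b=0$, $K'_\alpha=K_\alpha$ and $dm'_\alpha=dm_\alpha$.

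For fixed $h_b$, $b>k$, the common level sets of the left hand sides of~\eqref{rel} are graphs of closed forms. Therefore the left hand sides commute. This holds for an open set of values of $h_b$, hence for all values. In particular $\frac12K'_\alpha+m'_\alpha$ is a nondegenerate system. It is indecomposable, since its cubic form at $x_0$ is the restriction of $c$ to $U_j$.

Moreover, $K'_\alpha\,dm^b_\beta$ is symmetric in $\alpha$ and $\beta$. This says that the operator $dm'_\beta\mapsto dm^b_\beta$ lies in the algebra $Z$ of the block, which consists of scalars. So $dm^b_\beta=\varphi_b\,dm'_\beta$. Then $d\varphi_b\wedge dm'_\beta=0$ for all $\beta$, and $\varphi_b$ is constant. Thus~\eqref{rel} becomes
\begin{equation}\label{block}
\tfrac12K'_\alpha+\ell_0(h)\,m'_\alpha=\ell_\alpha(h),\qquad \ell_0=1+\textstyle\sum_{b>k}\varphi_bh_b,\quad\ell_\alpha=h_\alpha .
\end{equation}
For $k=3$ this is a block (T). It remains to find the indecomposable systems with at least four degrees of freedom.

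\section{Indecomposable systems in dimension at least four}\label{sec:indec}

Throughout this section the system~\eqref{Ham} is nondegenerate and indecomposable, and $n\geq4$.

\subsection*{A flat connection}

Let us use $x_a=m_a$ as coordinates. The matrix $\frac12\partial K_a(p,p)/\partial p_i$ is then the symmetric matrix $G(p)$. With $N_{ai}(p)=\frac12\partial K_a(p,p)/\partial x_i$, the second equation in~\eqref{det} reads
\[
NG=GN^T .
\]
Fix $x$. At a smooth point of $\Delta=0$ with $\ker G=\C v$ we get $N^Tv=\varphi v$ for a scalar $\varphi$. The function $\varphi$ is regular on the smooth locus and homogeneous of degree two. By normality (Lemma~\ref{L2}) it is the restriction of a quadratic form $\frac12\Phi(p,p)$. This form is unique because $\deg\Delta>2$.

On the smooth locus the adjugate of $G$ is a multiple of $vv^T$. So $\operatorname{adj}(G)(N-\frac12\Phi(p,p)\,\mathrm{Id})$ vanishes on $\Delta=0$ and is divisible by the reduced polynomial $\Delta$. Consequently
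\[
N=\tfrac12\Phi(p,p)\,\mathrm{Id}-G\,\Gamma(p),
\]
where the matrix $\Gamma(p)$ is linear in $p$. It is symmetric because $G^{-1}N$ is. Both $\Phi$ and $\Gamma$ are analytic in $x$, being the unique solution of a linear system. We read the coefficients in $\Gamma_{ij}(p)=\sum_l\Gamma^l_{ij}p_l$ as Christoffel symbols of a torsion--free connection $\nabla$. The last equation then becomes
\begin{equation}\label{nablaK}
\nabla K_\lambda=dm_\lambda\otimes\Phi .
\end{equation}
The curvature of $\nabla$ therefore satisfies
\[
R^\nabla(X,Y)\,K_\lambda=dm_\lambda(Y)\,\nabla_X\Phi-dm_\lambda(X)\,\nabla_Y\Phi .
\]
Thus $R^\nabla(X,Y)$ annihilates $G(u)$ whenever $u(X)=u(Y)=0$. Here we use $n\geq4$. For generic $X,Y$ these covectors $u$ contain a plane on which $\Delta$ has $n$ distinct roots. The corresponding pencil of forms is spanned by the unit matrix and a diagonal matrix with distinct entries. No nonzero endomorphism annihilates both. Hence $R^\nabla=0$, and then also $\nabla\Phi=0$.

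In affine coordinates $q$ of $\nabla$ the form $\Phi$ is constant, and by~\eqref{nablaK} we have $K_a=A_a+m_a\Phi$ with constant $A_a$. Therefore
\begin{equation}\label{normal}
H_a=\tfrac12A_a(p,p)+m_a(q)\big(1+\tfrac12\Phi(p,p)\big).
\end{equation}
For any functions of this form, $\{H_a,H_b\}$ equals $(1+\frac12\Phi(p,p))(K_a(dm_b,p)-K_b(dm_a,p))$ up to sign. So only the first equation in~\eqref{det} is left.

It is convenient to put $A_0=-\Phi$ and $m_0=1$. For $\lambda\in\C^{n+1}$ we write $A_\lambda=\sum_{a=0}^n\lambda_aA_a$ and $y_\lambda=\sum_{a=0}^n\lambda_am_a$, and similarly $\ell_\lambda$. The remaining equation and the relations~\eqref{block} become
\begin{align}
A_\lambda\,dy_\mu&=A_\mu\,dy_\lambda&&\text{wherever }y_\lambda=y_\mu=0,\label{proj}\\
\tfrac12A_\lambda(p,p)&=\ell_\lambda(h)&&\text{wherever }y_\lambda=0 .\label{projrel}
\end{align}
In this form they are unaffected by linear changes of $\lambda$, and by multiplication of all $y_\lambda$ by a common nonvanishing function. Nondegeneracy and indecomposability are unaffected too.

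\subsection*{Second derivatives of the scalar parts}

For a tangent vector $X$ let us define $\Sigma_X:U\to U$ by $\Sigma_X\,dm_a=\nabla_X\,dm_a$. Then $(\Sigma_Xu)(Y)$ is symmetric in $X$ and $Y$. Differentiating $K_a\,dm_b=K_b\,dm_a$ we find
\begin{equation}\label{E}
c(\Sigma_Xu,v,w)-c(u,\Sigma_Xv,w)=u(X)\Phi(v,w)-v(X)\Phi(u,w).
\end{equation}
By Lemma~\ref{L1} this determines $\Sigma_X$ up to a scalar, and the symmetry in $X,Y$ fixes that scalar. The second derivatives of $m$ are thus analytic functions of $m$ and $dm$. Hence \emph{for given $A_0,\dots,A_n$, a solution $m$ is determined by its value and differential at one point}.

Suppose first that $A_\lambda=0$ for some $\lambda\neq0$. Then $y_\lambda\neq0$, since the $K_a$ are linearly independent. We take $\lambda$ as the zeroth basis vector and divide all $y_\mu$ by $y_\lambda$. This gives a system with $\Phi=0$. By~\eqref{E} it has $\Sigma=0$, so its scalar parts are affine in $q$ and its cubic form is constant. The relations~\eqref{projrel} form an Airy block.

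From now on we assume that $\lambda\mapsto A_\lambda$ is injective.

\subsection*{A commutative algebra}

We work at the point $q=0$. Starting from $c(\Sigma_X\Sigma_Yu,v,w)$, we apply~\eqref{E} four times. We move $\Sigma_X$ from the first argument to the second, $\Sigma_Y$ from the first to the third, $\Sigma_X$ from the second to the first, and $\Sigma_Y$ from the third to the first. The two terms containing $(\Sigma_Yu)(X)=(\Sigma_Xu)(Y)$ cancel. With $\omega_X(u,v)=\Phi(u,\Sigma_Xv)-\Phi(\Sigma_Xu,v)$ the result is
\begin{equation}\label{comm}
\begin{split}
c([\Sigma_X,\Sigma_Y]u,v,w)={}&v(X)\,\omega_Y(u,w)-w(Y)\,\omega_X(u,v)\\
&+u(Y)\,\Phi(\Sigma_Xv,w)-u(X)\,\Phi(v,\Sigma_Yw).
\end{split}
\end{equation}
For $X=Y$ this says that $X\wedge\omega_X=0$. As $\omega_X$ is linear in $X$, exactness of the Koszul complex gives a fixed $\zeta\in U^*$ with $\omega_X(u,v)=u(X)\zeta(v)-v(X)\zeta(u)$. In other words,
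\[
\Psi_X(u,v)=\Phi(u,\Sigma_Xv)+v(X)\zeta(u)
\]
is symmetric in $u$ and $v$. When we substitute this into~\eqref{comm}, all terms with $\zeta$ cancel and the right hand side becomes $u(Y)\Psi_X(v,w)-u(X)\Psi_Y(v,w)$. Choosing $Y$ and $u$ with $u(Y)=1$ and $u(X)=0$, we see that there is $\xi_X\in U$, linear in $X$, such that
\begin{equation}\label{xi}
\Psi_X=c(\xi_X,\cdot,\cdot),\qquad[\Sigma_X,\Sigma_Y]u=u(Y)\xi_X-u(X)\xi_Y .
\end{equation}

Let $\hat U=U\oplus\C e$. We let each tangent vector $X$ act on $\hat U$, and we extend $c$ to a symmetric trilinear form $\hat c$ on $\hat U$, by
\begin{gather*}
Xu=\Sigma_Xu+u(X)e,\qquad Xe=-\xi_X,\\
\hat c(e,u,v)=-\Phi(u,v),\qquad\hat c(e,e,u)=-\zeta(u),\qquad\hat c(e,e,e)=t,
\end{gather*}
for $u,v\in U$. We claim that for a suitable $t$ every $X$ lies in $Z(\hat c)$.

Consider $D_X(\hat u,\hat v,\hat w)=\hat c(X\hat u,\hat v,\hat w)-\hat c(\hat u,X\hat v,\hat w)$, which is antisymmetric in its first two arguments. It vanishes on $U^3$ by~\eqref{E}. It also vanishes when exactly one argument is $e$ and the other two lie in $U$, because
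\[
\hat c(Xu,v,e)=-\Psi_X(u,v)=\hat c(u,v,Xe).
\]
Only $F(X,u)=D_X(u,e,e)$ remains. By~\eqref{xi} we have $XYu=YXu$ for $u\in U$, and so
\[
0=D_X(Yu,u,e)+D_Y(u,Xu,e)=u(X)F(Y,u)-u(Y)F(X,u).
\]
Hence $F(X,u)$ is a constant multiple of $u(X)$. A change of $t$ adds an arbitrary such multiple to $F$, which proves the claim.

Let us identify $\lambda\in\C^{n+1}$ with $dy_\lambda(0)+y_\lambda(0)e\in\hat U$. Then $A_\lambda$ is the restriction of $\hat c(\lambda,\cdot,\cdot)$ to $U$. By injectivity, $\hat c$ is not a cone.

Next, $\hat c(u_0,\cdot,\cdot)$ is nondegenerate for some $u_0\in\hat U$. We see this by the classical argument of Gordan and Noether. Otherwise $\hat c(\hat u,\cdot,\cdot)$ would have a one--dimensional kernel $\C\hat v$ for generic $\hat u$. Differentiating $\hat c(\hat u,\hat v,\cdot)=0$ and evaluating on $\hat v$ gives $\hat c(\hat v,\hat v,\cdot)=0$. The projective set of such $\hat v$ does not meet the hyperplane $\mathbb P(U)$, so it is finite. Then $\hat v$ has a constant direction and $\hat c$ is a cone, a contradiction.

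By Lemma~\ref{L1}, $\A=Z(\hat c)$ is a commutative algebra, and the map $T\mapsto Tu_0$ is injective on it. It contains the $(n+1)$--dimensional space spanned by $1$ and the operators $X$. Thus it equals this space, and $\hat U=\A u_0$.

Let $\tau(T)$ be the coefficient of $e$ in $Tu_0$. Since the coefficient of $e$ in $Xu$ is $u(X)$, the pairing $\tau(TT')$ is nondegenerate. Under $T\mapsto Tu_0$, the space $U$ corresponds to $\ker\tau$, and a covector $p\in\ker\tau$ takes the value $\tau(pX)$ on $X$. Furthermore
\[
\hat c(Tu_0,T'u_0,T''u_0)=\hat c(TT'T''u_0,u_0,u_0)=\tau(sTT'T'')
\]
for some $s\in\A$, which is invertible because $\hat c$ is not a cone. We relabel the element $s^{-1}\lambda u_0$ of $\hat U\cong\C^{n+1}$ by $\lambda\in\A$. Then $A_\lambda(p,p)=\tau(\lambda p^2)$.

Consider now the functions $\tilde y_\lambda(q)=\tau(\lambda s^{-1}e^q)$. At $q=0$ they have the same values and differentials as $y_\lambda$. Where $\tilde y_\mu=0$, the differential $d\tilde y_\mu$ is the element $\mu s^{-1}e^q$ of $\ker\tau$. There $A_\lambda(d\tilde y_\mu,p)=\tau(\lambda\mu s^{-1}e^qp)$, which is symmetric in $\lambda$ and $\mu$. So the $\tilde y_\lambda$ satisfy~\eqref{proj}. By the uniqueness established above, they coincide with the $y_\lambda$ up to a common factor. After a shift of $q$ by $\log s$ we arrive at
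\begin{equation}\label{model}
A_\lambda(p,p)=\tau(\lambda p^2),\qquad y_\lambda=\tau(\lambda e^q).
\end{equation}
Writing $\ell_\lambda(h)=\tau(\lambda\,\ell(h))$, we see that~\eqref{projrel} says $\ell(h)-\frac12p^2\in\C e^q$.

It remains to identify $\A$ and $\tau$. By (N2), the hyperplane $\ker\tau$ contains no nonzero $p$ with $p^2=0$. Hence $\A$ contains no plane of elements with zero square. Since $\tau(TT')$ is nondegenerate, each local factor of $\A$ has a one--dimensional socle $\mathfrak m^r$, where $\mathfrak m$ is its maximal ideal. A forbidden plane would be provided by
\begin{itemize}
\item the socles of two factors with $r\geq1$,
\item a plane in $\mathfrak m^{r-1}$, if $r\geq3$,
\item the socle and an isotropic vector of the squaring map $\mathfrak m/\mathfrak m^2\to\mathfrak m^2$, if $r=2$ and $\dim\mathfrak m/\mathfrak m^2\geq2$.
\end{itemize}
This leaves the three algebras listed in (L). Any other form with nondegenerate pairing is $\tau(s\,\cdot)$ with $s$ invertible. The substitution $p\mapsto s^{-1}p$, a shift of $q$ and a redefinition of $\ell$ remove this freedom. We have obtained a Lauricella block.

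To prove the converse part of Theorem~\ref{T1}, note that the data of (A) and (L) satisfy~\eqref{proj}, and that~\eqref{det} is preserved when all $m_a$ are multiplied by a constant. So for fixed $h$ the relations of all blocks can be written as the vanishing of $n$ mutually commuting functions. These functions are an invertible matrix, depending on $x$, applied to $H-h$. Evaluating their brackets on the level set $H=h$ gives $\{H_a,H_b\}=0$. This completes the proof of Theorem~\ref{T1}.

\section{Spaces of constant curvature}\label{sec:curv}

We now prove Theorem~\ref{T2}. The real operators in $Z(c)$ are self--adjoint with respect to $K_1=g^{-1}$. Hence the splitting of Section~\ref{sec:split} and the connection of Section~\ref{sec:indec} are real.

Consider a block of dimension $k\geq4$. Let $q$ be its real affine coordinates and $z$ the remaining coordinates. We normalize the $y_\lambda$ to be affine functions in case (A) and as in~\eqref{model} in case (L). They are then entire, and $q\mapsto[y]$ is a local isomorphism $\C^k\to\mathbb P^k$. We shall continue the metric analytically in $q$ and examine its curvature where it degenerates.

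\begin{lemma}\label{L3}
Let $\mu\neq0$. If $y_\mu$ has zeros in $\C^k$, then $A_\mu\,dy_\mu\neq0$ at a generic zero. If it has none, then $A_\mu$ has rank at most one.
\end{lemma}

\begin{proof}
In case (A) we have $A_\mu=G(dy_\mu)$, and the statement follows from smoothness of $c$. In case (L), let $\Pi=\{y\in\A:\tau(\mu y)=0\}$. If $y_\mu$ has no zeros, then $\Pi$ contains no invertible element and so is a maximal ideal. Then $\tau(\mu\,\cdot)$ is a multiple of a character, and $A_\mu$ has rank at most one.

Suppose now that $A_\mu\,dy_\mu$ vanishes on a nonempty open part of the zero set. This means that $\mu^2\Pi\subset\C1$. Multiplication by $\mu^2$ then has rank at most two, so $\mu$ is not invertible and $\mu^2\Pi=0$. If $\mu^2\neq0$, then $\Pi$ is the annihilator of $\mu^2$. If $\mu^2=0$, then $\mu$ is a multiple of $\varepsilon^{d-1}$ with $d\geq2$. In both cases $\Pi$ is a proper ideal and contains no $e^q$, a contradiction.
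\end{proof}

Let us write the relations of the other blocks as $\frac12K'_s(p_z,p_z)=S_s(z;h)$, $s=1,\dots,n-k$. Setting $p=0$, i.e.\ $h=m(q,z)$, gives $S_s=0$ and $\ell_\lambda=\varrho\,y_\lambda(q)$ for a function $\varrho\neq0$. The $y_\lambda$ are linearly independent functions of $q$. So for fixed $z$ the $\ell_\lambda$ and the $S_s$ together yield a basis of the affine functions of $h$. We expand
\begin{equation}\label{expand}
1=\ell_\alpha+\textstyle\sum_s\alpha_sS_s,\qquad h_1=\ell_\beta+\sum_s\beta_sS_s,
\end{equation}
where $\alpha,\beta\in\C^{k+1}$ and $\alpha_s,\beta_s$ depend on $z$. It follows that $V=y_\beta/y_\alpha$. By~\eqref{projrel},
\[
g^{-1}=A_{\beta-V\alpha}+\textstyle\sum_s(\beta_s-V\alpha_s)K'_s .
\]
In particular $\alpha$ and $\beta$ are independent, and $g^{-1}$ depends on $q$ only through $V$, in an affine way. This real pencil of forms contains a definite member, so it can be diagonalized. Near a generic $z$ we get $TM=\bigoplus E_i$ and
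\[
g=\sum_i\frac{g_i}{t_i},\qquad t_i=a_i-b_iV=\frac{y_{\mu_i}}{y_\alpha},\qquad\mu_i=a_i\alpha-b_i\beta .
\]
Here $E_i,g_i,a_i,b_i$ depend on $z$ only, $g_i$ has kernel $\bigoplus_{j\neq i}E_j$, and the pairs $(a_i,b_i)$ are pairwise nonproportional. The span $F$ of the vectors $\partial/\partial q$ is the sum of its intersections with the $E_i$.

For vectors $X,Y$ with constant components,
\begin{equation}\label{Riem}
\begin{split}
R(X,Y,Y,X)={}&\partial_X\partial_Yg(X,Y)-\tfrac12\partial_X^2g(Y,Y)-\tfrac12\partial_Y^2g(X,X)\\
&+g^{-1}(\Gamma_{XY},\Gamma_{XY})-g^{-1}(\Gamma_{XX},\Gamma_{YY}),
\end{split}
\end{equation}
where $2\Gamma_{XY}=\partial_Xg(Y,\cdot)+\partial_Yg(X,\cdot)-d(g(X,Y))$. This must equal $\kappa(g(X,X)g(Y,Y)-g(X,Y)^2)$ identically in $q\in\C^k$. We fix $z$. We shall use that the first derivatives of a form of constant rank vanish on pairs of vectors from its kernel.

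\emph{Step 1: at most one $b_i$ is nonzero.} Let $b_i\neq0$, and suppose that $y_{\mu_i}$ has zeros. Take $X\in E_i$ and $Y\in F\cap E_j$ with $j\neq i$. Near a generic zero of $t=t_i$ the inverse metric is regular, and
\[
\Gamma_{XY}=-\frac{\partial_Yt}{2t^2}\,g_i(X,\cdot)+O(t^{-1}),\qquad\Gamma_{XX}=O(t^{-2}),\qquad\Gamma_{YY}=O(1).
\]
The first two terms in~\eqref{Riem} are $O(t^{-2})$. The third and the fourth give
\[
R(X,Y,Y,X)=\big(-1+\tfrac14\big)\,g_i(X,X)\,(\partial_Yt)^2\,t^{-3}+O(t^{-2}).
\]
Constant curvature allows only a simple pole, so $\partial_Yt=0$ on $t=0$. These vectors $Y$ span the image of $A_{\mu_i}$. Thus $A_{\mu_i}\,dy_{\mu_i}=0$ there, contrary to Lemma~\ref{L3}. Hence $y_{\mu_i}$ has no zeros and $A_{\mu_i}$ has rank at most one. This means that $\dim(F\cap E_i)\geq k-1$, which is possible for at most one $i$.

\emph{Step 2: all $b_i$ vanish.} Suppose that $b_1\neq0$. Then $g=\sigma g_1+g'$, where $\sigma=y_\alpha/y_{\mu_1}$ and $g'$ depends only on $z$. The image of $A_\alpha$ is $F\cap E_1$, of dimension at least three. By Lemma~\ref{L3}, $\sigma$ has zeros, and at a generic one $d\sigma$ does not vanish on $F\cap E_1$. Let $X,Y\in F\cap E_1$ be orthonormal for $g_1$. The second derivatives in~\eqref{Riem} are bounded near that zero, and we find
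\[
R(X,Y,Y,X)=\frac{3(\partial_X\sigma)^2+3(\partial_Y\sigma)^2-g_1^{-1}(d\sigma,d\sigma)}{4\sigma}+O(1).
\]
So $(\partial_X\sigma)^2+(\partial_Y\sigma)^2$ is the same for all orthonormal pairs. In dimension at least three this gives $(\partial_X\sigma)^2=(\partial_Y\sigma)^2$ for all such pairs. Hence $d\sigma$ vanishes on $F\cap E_1$, a contradiction.

\emph{Step 3: the form of the Hamiltonian.} We now know that $g$ does not depend on $q$. So $A_\alpha=0$ and $\alpha_s=0$. The block is therefore an Airy block, with $\ell_0=\ell_\alpha=1$. For some $u(z)\in U$, the inverse metric on the leaves $z=\mathrm{const}$ is $G(u(z))$, and $V=\langle u(z),q\rangle+V'(z)$.

The leaves are flat, and the fields $\partial/\partial z$ are parallel in their normal bundles. By the Ricci equation the shape operators $L_\nu$ commute. Their eigenvalues are thus $g(\eta_i,\nu)$ for some normal vectors $\eta_1,\dots,\eta_k$. The Gauss equation gives $g(\eta_i,\eta_j)=-\kappa$ for $i\neq j$. Hence $L_{\eta_i}+\kappa\,\mathrm{Id}$ has rank at most one.

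With both indices raised, $L_\nu$ is $\pm\frac12G(\partial_\nu u)$, so this operator becomes a form $G(v)$ with $v\in U$. Such a form cannot have rank one. Indeed, if $G(v)=l\otimes l\neq0$, then either $l(v)=0$ and $Q(v)=0$, or $U=\C v\oplus\ker l$ decomposes $c$. Therefore $g(\eta_i,\eta_i)=-\kappa$ as well.

It follows that $\kappa\leq0$ and that all $\eta_i$ are equal, and zero if $\kappa=0$. Consequently $u(z)=\rho(z)u_0$ with $u_0$ constant, and $\rho$ is constant if $\kappa=0$. In suitable orthonormal coordinates $q$ we obtain~\eqref{warp}.

Finally, the bracket in~\eqref{warp} is the integral $I=\langle u_0,\ell(H)\rangle$. By~\eqref{expand}, $H_1$ is determined by $I$ and the relations of the other blocks. In all large blocks at once, let us fix the remaining $k-1$ components of $\ell(h)$ at constant values. We then replace each such block by the $k$ separated relations $\frac12p_i^2+\delta_{i1}fq_1=I_i$, and substitute $I=\sum I_i$ into the relations of the other blocks. The result is a composition of blocks (S) and (T) which contains $H_1$. This proves Theorem~\ref{T2}.

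\section{Quadratically integrable nonseparable system in any dimension}\label{sec:example}

The functions~\eqref{Laur} are of the form~\eqref{normal} and satisfy~\eqref{det}, so they commute. They arise from (L) with $\A=\C^{n+1}$, momentum $(-\sum p_i,p_1,\dots,p_n)$, position $(\mathrm i\pi,q_1,\dots,q_n)$ and $\ell(h)=(-w_0,h_1,\dots,h_n)$. Up to additive constants and signs they are symbols of the operators of Lauricella's hypergeometric system $F_C$, cf.~\cite{HT}. This explains the name of the block.

Let $y_i=e^{q_i}$, let $e_i$ be the standard basis and let $\mathbf 1=\sum e_i$. Then $K_i=e_ie_i^T+y_i\mathbf 1\mathbf 1^T$. Condition (N1) is obvious, and (N2) holds for small $y$. If all $K_iT$ are symmetric, then $e_i\wedge T^Te_i=-y_i\,\mathbf 1\wedge T^T\mathbf 1$. A bivector divisible by every $e_i$ is zero for $n\geq3$. So $\mathbf 1$ and all $e_i$ are eigenvectors of $T^T$, and $T$ is a scalar. By Lemma~\ref{L1} the system is indecomposable.

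Let $J=\frac12K(p,p)+m$ be a locally defined integral of $H=\sum H_i$. The Killing equation and $dm=K\,dV$ prolong to a linear first order system for finitely many unknowns. Its coefficients are analytic on $\R^n$ and holomorphic in $y$ near $y=0$. Hence $J$ continues to the region of small $|y_i|$, where the system has regular singularities. There
\[
J=\textstyle\sum_\nu e^{\nu\cdot q}J_\nu(q,p),
\]
with $J_\nu$ polynomial in $q$ and with $\nu$ running through finitely many translates of $\mathbb N^n$.

If $\nu$ is a minimal exponent, then $e^{\nu\cdot q}J_\nu$ commutes with $\frac12\sum p_i^2$. It is therefore polynomial in $q$, so $\nu=0$. Thus a nonzero integral has $J_0\neq0$, and $J_0=\frac12K^0(p,p)+\mathrm{const}$, where $K^0$ is a Killing tensor of the flat metric. The terms with $e^{q_i}$ in $dm=K\,dV$ give a polynomial $\varphi$ such that
\[
K^0_{ii}=\varphi+\partial_i\varphi,\qquad K^0_{ij}=\partial_j\varphi\quad(j\neq i).
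\]
The Killing equation $\partial_iK^0_{ii}=0$ implies $\partial_i\varphi=0$. Then $\partial_jK^0_{ii}+2\partial_iK^0_{ij}=0$ implies $\partial_j\varphi=0$. Hence $K^0$ is constant and diagonal. Subtracting a combination of $1$ and the $H_i$ we can make $J_0=0$, and then $J=0$.

The even and odd parts of an integral are conserved separately. The square of a first order integral would be a combination of $1$ and the $H_i$ with zero scalar part, which is impossible unless it vanishes. So we have found all integrals of order at most two.

A natural Hamiltonian which separates on a Riemannian manifold has either a first order integral, or $n$ independent quadratic integrals with simultaneously diagonal leading parts, see~\cite{Ben}. Ours has neither. This proves Theorem~\ref{T3}.

\section{Conclusions}

We have shown that the case omitted in~\cite{MSVW} can be controlled in every dimension. The reason is that the first order involutivity conditions turn the Killing tensors into the polar quadrics of one cubic form. For nondegenerate systems, arbitrary functions are attached to the separated variables, whereas the potential of any larger block is fixed by its Killing tensors up to a factor and additive constants. Indecomposable systems with $n\geq4$ belong to two explicit series. In Euclidean space the only such Hamiltonian describes motion in a uniform field. Thus the potential of~\cite{Snobl} has no indecomposable nondegenerate analogue in higher--dimensional Euclidean spaces, although curved analogues exist in every dimension.

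Two problems are left aside. First, we have not listed the three--dimensional blocks. Equation~\eqref{nablaK} holds for them too, but our proof that the connection is flat does not apply. Second, our results say nothing about degenerate systems. Condition (N1) fails for pure geodesic flows, unless their Killing tensors admit independent potentials. Condition (N2) fails, for instance, for the entries of $PXP+X^{-1}$, where $X$ and $P$ are canonically conjugate symmetric matrices of size at least two. Up to a gauge transformation, these are the symbols of the commuting Bessel operators of a symmetric cone~\cite{FK}. This suggests that a classification without (N2) would have to involve Jordan algebras.

\end{document}
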